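\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,mathtools}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newcommand{\cc}{\mathbb C}
\newcommand{\zz}{\mathbb Z}
\newcommand{\fq}{\mathfrak q}
\newcommand{\calo}{\mathcal O}
\newcommand{\calh}{\mathcal H}
\newcommand{\calf}{\mathcal F}
\newcommand{\calj}{\mathcal J}
\newcommand{\calm}{\mathcal M}
\newcommand{\calp}{\mathcal P}
\newcommand{\calr}{\mathcal R}
\newcommand{\Herm}{\mathcal{H}erm}
\newcommand{\bfun}{\mathbf 1}
\newcommand{\lra}{\leftrightarrow}
\newcommand{\vp}{\varpi}
\newcommand{\ve}{\varepsilon}
\newcommand{\lam}{\lambda}
\newcommand{\Lam}{\Lambda}
\newcommand{\e}{\mathrm e}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Lie}{Lie}
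\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Orb}{Orb}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Sph}{Sph}
\DeclareMathOperator{\Sat}{Sat}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sspan}{span}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\theoremstyle{remark}
\newtheorem{Rem}[Thm]{Remark}

\title[Relative endoscopic transfer]{Endoscopic transfer and the spherical fundamental lemma for unitary Friedberg--Jacquet periods}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the endoscopic fundamental lemma for every spherical function on the symmetric variety $U(2n)/U(n)\times U(n)$, in every residue characteristic. We also prove that smooth endoscopic transfers exist on this variety and on its Lie algebra over any $p$-adic field. On the Lie algebra this was conjectured by Leslie, and we show that the transfer there commutes with the Fourier transform.
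\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
This paper proves two statements on $p$-adic orbital integrals that are called for by the stabilization of the relative trace formula of $U(2n)/U(n)\times U(n)$. They are the fundamental lemma for arbitrary spherical functions (Theorem \ref{T:FL}) and the existence of smooth transfer (Theorem \ref{T:transfer}). Both extend the fundamental lemma of Leslie \cite{LeFL}, which concerns the unit function on the Lie algebra. We first describe where the problem comes from.

\subsection{Global motivation}
Let $W_1$ and $W_2$ be Hermitian spaces of dimension $n$ for a quadratic extension of number fields. The integrals of cusp forms on $U(W_1\oplus W_2)$ over $U(W_1)\times U(W_2)$ are the \emph{unitary Friedberg--Jacquet periods}. They are expected to detect the non-vanishing of central values of base change $L$-functions. Leslie, Xiao and Zhang have proved cases of this by comparing relative trace formulas, under local hypotheses that suppress the unstable terms (see \cite{LXZ}).

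To treat those terms, Leslie introduced a theory of relative endoscopy \cite{LeEnd,LeDesc}. As for the Arthur--Selberg trace formula, three local results are wanted. The fundamental lemma for the unit handles almost all places. Smooth transfer handles the others. The fundamental lemma for the Hecke algebra lets one separate the spectral terms by their Hecke eigenvalues. We supply the last two at the finite places.

\subsection{Local theory of endoscopy and the main results}
Let $E/F$ be a quadratic extension of $p$-adic fields, and let $V,V'$ be Hermitian spaces of dimension $n$. The symmetric variety $Q(V,V')$ consists of the non-degenerate $n$-dimensional subspaces of $V\oplus V'$. Its Lie algebra is $\fq(V,V')=\Hom_E(V,V')$. A decomposition $n=a+b$ gives the endoscopic varieties $Q(V_a,V_\alpha)\times Q(V_b,V_\beta)$ and their Lie algebras. Here $U(V_a)$ and $U(V_b)$ are quasi-split, while $V_\alpha$ and $V_\beta$ are arbitrary of dimensions $a$ and $b$. The matching of test functions is recalled in Section \ref{S:endoscopy}.

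The following was known. For $E/F$ unramified, the unit functions on the Lie algebras match \cite[Theorem 1.3]{LeFL}. The unit functions on the varieties match if $p$ is odd and large in terms of $F/\mathbb Q_p$ \cite{LeDesc}. Hameister and Leslie \cite{HL} recently proved the fundamental lemma for the unit on a twisted form of the variety, by geometric methods that also apply to the Lie algebra here. Smooth transfer is \cite[Conjecture 4.4]{LeEnd}. It was established in \cite{LeEnd,LeDesc} for functions supported in certain open dense subsets.

Suppose first that $E/F$ is unramified and that $V=V'=V_n$ is split. Put $Q_n=Q(V_n,V_n)$, let $K\subset U(V_n\oplus V_n)$ be the standard hyperspecial subgroup, and put $\calh(Q_n)=C_c^\infty(Q_n)^K$. There is a spherical transform $\Sph$ identifying $\calh(Q_n)$ with the representation ring of $\Sp_{2n}(\cc)$. For odd $p$ this is due to Hironaka and Komori \cite{HK}; we construct it for all $p$ in Section \ref{S:spherical}. Restriction to $\Sp_{2a}(\cc)\times\Sp_{2b}(\cc)$ then defines
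\[
\xi:\calh(Q_n)\longrightarrow\calh(Q_a)\otimes\calh(Q_b).
\]

\begin{Thm}\label{T:FL}
Let $E/F$ be unramified, of any residue characteristic. Every $f\in\calh(Q_n)$ matches $\xi(f)$ on $Q_a\times Q_b$, and matches $0$ on the endoscopic varieties with $V_\alpha$ or $V_\beta$ non-split.

In particular, let $h$ lie in the spherical Hecke algebra of $U(2n)$, and let $h'$ be its image in that of $U(2a)\times U(2b)$ under restriction of Satake transforms. Then $h*\bfun_{Q_n(\calo_F)}$ matches $h'*(\bfun_{Q_a(\calo_F)}\otimes\bfun_{Q_b(\calo_F)})$.
\end{Thm}

The module $\calh(Q_n)$ is free of rank $2^n$ over the Hecke algebra, so the first assertion is stronger than the second. Our next result needs no hypothesis on ramification.

\begin{Thm}\label{T:transfer}
Let $E/F$ be any quadratic extension of $p$-adic fields. Let $V,V'$, $n=a+b$ and $V_\alpha,V_\beta$ be arbitrary.
\begin{enumerate}
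\item Every $f\in C_c^\infty(\fq(V,V'))$ has a smooth transfer to $\fq(V_a,V_\alpha)\times\fq(V_b,V_\beta)$.
\item If $f$ and $f'$ match on these Lie algebras, then so do their Fourier transforms $\calf f$ and $\calf f'$, normalized as in \eqref{E:Fourier}.
\item Every $f\in C_c^\infty(Q(V,V'))$ has a smooth transfer to $Q(V_a,V_\alpha)\times Q(V_b,V_\beta)$.
\end{enumerate}
\end{Thm}

Along the way we prove the fundamental lemma for all spherical functions on the variety of invertible Hermitian matrices (Theorem \ref{T:Herm}). This extension of \cite[Theorem 3.5]{LeFL} was proposed in \cite[Remark 3.7]{LeFL}. We do not treat archimedean fields, fields of positive characteristic, or the twisted variety of \cite{HL}.

\subsection{Outline of the proof}
Part \ref{Part1} proves Theorem \ref{T:transfer}. Following \cite{LeEnd}, we contract $f$ to a function $r_!f$ on the space $\Herm(V)$ of self-adjoint operators. This function is singular along $\det=0$, which is why the known transfer on $\Herm(V)$ does not apply to it. Its Fourier transform, however, is a Siegel--Weil section. It extends smoothly to the Lagrangian Grassmannian compactifying $\Herm(V)$, and by Kudla and Sweet \cite{KS} every section arises this way. We show that a section can be moved off the unstable locus of the Grassmannian without changing its image in the $U(V)$-coinvariants. The semistable locus is covered by M\"obius translates of $\Herm(V)$, and there the classical transfer applies. An $L^2$-estimate justifies passing back and forth by the Fourier transform.

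Part \ref{Part2} proves Theorem \ref{T:FL}. We view $Q_n$ as an open subset of a Grassmannian, on which the standard intertwining operator of $\GL_{2n}(E)$ acts. This is a $p$-adic cosine transform (compare \cite{OP}). In one affine chart it is built from Fourier transforms on $\fq$, so it preserves matching by Theorem \ref{T:transfer}(2). In a second chart we compute that it multiplies $\Sph(f)$ by a gamma factor. The coefficients of that factor generate the representation ring, so the theorem reduces to the unit. We deduce the case of the unit from \cite[Theorem 3.5]{LeFL}.

The idea of generating a spherical fundamental lemma from the unit by means of gamma factors is taken from Mao and Wan \cite{MW1,MW2}, who use it for other comparisons. Our proof of Theorem \ref{T:Herm} follows \cite{MW1} closely. The use of Fourier transforms and the Weil representation to propagate matching goes back to \cite{Wal97,KV,BP21}.

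\subsection{Preliminaries}
We write $v$ and $|\cdot|$ for the normalized valuation and absolute value of $F$, $\vp$ for a uniformizer and $q$ for the size of the residue field. Let $\eta$ be the quadratic character of $E/F$, and put
\[
\nu(x)=\eta(x)|x|\qquad(x\in F^\times).
\]
Fix a non-trivial additive character $\psi$ of $F$. For a Hermitian space $V$ we put $\epsilon(V)=\eta(\det V)$, and $*$ denotes the adjoint. The characteristic polynomial $\chi(y)$ of $y\in\Herm(V)$ has coefficients in $F$. The Fourier transform on $\Herm(V)$ is
\[
\hat\varphi(y)=\int\varphi(Y)\psi(\tr yY)\,dY,
\]
with the self-dual measure, and $\check\varphi$ is its inverse. Tori carry the Haar measure giving volume $1$ to the maximal compact subgroup. The measures on unitary groups are arbitrary in Part \ref{Part1}.

\part{Smooth transfer}\label{Part1}

\section{Relative endoscopy}\label{S:endoscopy}

\subsection{Orbital integrals and matching}
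Put $H=U(V)\times U(V')$, and let $\pi$ be the projection of $V\oplus V'$ onto $V$. We identify a point of $Q(V,V')$ with the orthogonal projector $x$ onto it. We use three spaces, each with a contraction map $r$ to $\Herm(V)$:
\begin{itemize}
\item $\Herm(V)$ with the action of $U(V)$, where $r$ is the identity;
\item $\fq(V,V')$ with the action of $H$, where $r(Z)=Z^*Z$;
\item $Q(V,V')$ with the action of $H$, where $r(x)=\pi x|_V$.
\end{itemize}
A point $x$ is regular semi-simple if $P=\chi(r(x))$ is separable, with $P(0)\ne0$ in the second case and $P(0)P(1)\neq0$ in the third. Its stabilizer is then the centralizer of $r(x)$ in $U(V)$. Moreover $\epsilon(V)\epsilon(V')$ equals $\eta(\det r(x))$ in the second case and $\eta(\det(r(x)-r(x)^2))$ in the third. Thus $P$ determines $V'$, and it is convenient to put
\[
\fq(V)=\bigsqcup_{V'}\fq(V,V'),\qquad Q(V)=\bigsqcup_{V'}Q(V,V'),
\]
the unions running over isomorphism classes of dimension $n$.

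Let $n=a+b$ with $a,b\geq0$. Let $P_a,P_b$ be monic polynomials of degrees $a,b$ with separable product. Put $D(P_a,P_b)=\prod(x_a-x_b)$, where $x_a$ and $x_b$ run over their roots. For a function $f$ on one of our three spaces, set
\begin{equation}\label{E:kappa}
\Orb^{a,b}(f;P_a,P_b)=\nu(D(P_a,P_b))\sum_x\epsilon\big(\ker P_b(r(x))\big)\Orb(f,x).
\end{equation}
The sum is over the regular semi-simple orbits with $\chi(r(x))=P_aP_b$, and may be empty.

Fix any $V_a,V_b$ of dimensions $a,b$ with quasi-split unitary groups. Let $f'$ be a function on $\Herm(V_a)\times\Herm(V_b)$, on $\fq(V_a)\times\fq(V_b)$ or on $Q(V_a)\times Q(V_b)$, respectively. Let $\SO(f';P_a,P_b)$ be the sum of its orbital integrals over the orbits with invariants $(P_a,P_b)$.

\begin{Def}\label{D:match}
We say that $f$ and $f'$ \textbf{match}, and write $f\lra f'$, if for almost all $(P_a,P_b)$ the orbital integrals converge absolutely and
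\[
\Orb^{a,b}(f;P_a,P_b)=\SO(f';P_a,P_b).
\]
\end{Def}

For test functions both sides are locally constant on the regular semi-simple locus, so the identity then holds at all its points. Matching is preserved if both functions are multiplied by the same function of $P_aP_b$.

\begin{Rem}
Expression \eqref{E:kappa} is the $\kappa$-orbital integral times the transfer factor of \cite[Section 2]{LeFL}, up to the constant $\epsilon(V_b)$. The contractions of \cite{LeFL,LeDesc} are $-r$ on $\fq$ and $2r-1$ on $Q$. These change the transfer factor by the constants $\nu(-1)^{ab}$ and $\nu(2)^{ab}$, which are $1$ in the unramified situations of those papers. The components indexed by $(V_\alpha,V_\beta)$ have disjoint sets of invariants. So Definition \ref{D:match} amounts to Leslie's definition for all $(V_\alpha,V_\beta)$ at once, including his vanishing condition.
\end{Rem}

We rely on classical endoscopy for unitary Lie algebras in the following form \cite{Wal97,Wal06,LN}; see \cite{Xiao} for a local proof.

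\begin{Thm}\label{T:classical}
Every $\varphi\in C_c^\infty(\Herm(V))$ matches some $\varphi'\in C_c^\infty(\Herm(V_a)\times\Herm(V_b))$. There is a constant $\gamma\in\cc^\times$ such that, for such test functions, $\varphi\lra\varphi'$ if and only if $\hat\varphi\lra\gamma\hat\varphi'$.
\end{Thm}

\subsection{M\"obius transformations}
For $g=(g_{ij})\in\GL_2(F)$ and a function $\varphi$ on $\Herm(V)$, put
\[
(\varphi|g)(y)=\nu(\det(g_{21}y+g_{22}))^{-n}\,\varphi\big((g_{11}y+g_{12})(g_{21}y+g_{22})^{-1}\big).
\]
On $\Herm(V_a)\times\Herm(V_b)$ we act in each variable, with $a$ and $b$ in place of $n$.

If $Z\in\fq(V,V')$ and $1+Z^*Z$ is invertible, the graph $x_Z$ of $Z$ lies in $Q(V,V')$, and $r(x_Z)=(1+Z^*Z)^{-1}$. This $H$-equivariant chart covers exactly the points with $r(x)$ invertible. For a function $f$ on $Q(V)$, put
\[
f^\flat(Z)=\nu(\det(1+Z^*Z))^{-n}f(x_Z).
\]

\begin{Lem}\label{L:Mobius}
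\begin{enumerate}
\item If $\varphi\lra\varphi'$ on $\Herm(V)$, then $\varphi|g\lra\nu(\det g)^{-ab}\varphi'|g$.
\item We have $f\lra f'$ on $Q(V)$ if and only if $f^\flat\lra\eta(-1)^{ab}f'^\flat$ on $\fq(V)$.
\item The involution $x\mapsto1-x$ of $Q(V)$ preserves matching up to the factor $\eta(-1)^{ab}$.
\end{enumerate}
\end{Lem}
\begin{proof}
A M\"obius transformation commutes with conjugation. It preserves centralizers and the decomposition $V=\ker P_a(y)\oplus\ker P_b(y)$. It multiplies $D(P_a,P_b)$ by $(\det g)^{ab}j_a^{-b}j_b^{-a}$, where $j_a$ and $j_b$ are the determinants of $g_{21}y+g_{22}$ on the two summands. Now (1) follows from
\[
\nu(j_aj_b)^{-n}\nu(j_a)^b\nu(j_b)^a=\nu(j_a)^{-a}\nu(j_b)^{-b}.
\]
Parts (2) and (3) are the same computation for $y\mapsto(1+y)^{-1}$ and $y\mapsto1-y$.
\end{proof}

\section{The Weil representation and transfer on the Lie algebra}

\subsection{Siegel--Weil sections}
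Let $X(V)\subset\Herm(V)$ be the set of invertible elements. For $f\in C_c^\infty(\fq(V))$ define a function on $X(V)$ by
\[
r_!f(Z^*Z)=\int_{U(V')}f(uZ)\,du\qquad(Z\in\fq(V,V')\text{ invertible}).
\]
It is locally constant on $X(V)$, has bounded support, and has the same orbital integrals as $f$ \cite[Lemma 2.5]{LeFL}. Up to a constant $c_{V'}>0$ on each component, it is the density of the push-forward of $f\,dZ$. Hence
\[
\Phi_f(y):=\widehat{r_!f}(y)=\sum_{V'}c_{V'}\int_{\fq(V,V')}f(Z)\psi(\tr yZ^*Z)\,dZ.
\]
Let $\gamma(V,V')$ be the Weil index of $\psi(\tr Z^*Z)$ on $\fq(V,V')$. With the self-dual measure, put
\begin{equation}\label{E:Fourier}
\calf f(Y)=\gamma(V,V')^{-1}\int_{\fq(V,V')}f(Z)\,\psi(\Tr_{E/F}\tr ZY^*)\,dZ.
\end{equation}
The form $\tr yZ^*Z$ has Weil index $\eta(\det y)^n\gamma(V,V')$. So Weil's formula for the Fourier transform of a Gaussian gives
\begin{equation}\label{E:sigma}
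\Phi_{\calf f}=\Phi_f|\sigma,\qquad \sigma=\begin{pmatrix}0&-1\\1&0\end{pmatrix}.
\end{equation}

Give $\mathbb W=V\oplus V$ the split skew-Hermitian form $(v_1,w_2)-(v_2,w_1)$. A \emph{frame} is a pair $(A,B)\in\End(V)^2$ mapping $V$ isomorphically onto a Lagrangian of $\mathbb W$. Fix a unitary character $\mu$ of $E^\times$ extending $\eta^n$. Let $I(V)$ be the space of locally constant functions on frames such that
\[
\Phi(Ag,Bg)=\mu(\det g)^{-1}|\det g|_E^{-n/2}\Phi(A,B)\qquad(g\in\GL(V)).
\]
This is the degenerate principal series of $U(\mathbb W)$ at $s=0$. The graphs of elements of $\Herm(V)$ form a dense open subset of the Lagrangian Grassmannian. We therefore identify $\Phi$ with the function $\Phi(y)=\Phi(1,y)$. It lies in $L^2(\Herm(V))$, because $|\Phi|^2$ is a smooth density on the compact Grassmannian. The space $I(V)$ is stable under conjugation by $U(V)$ and under the operators $\Phi\mapsto\Phi|g$, and these actions commute.

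By \cite[Theorem 1.2]{KS}, $I(V)$ is the direct sum of the spaces of Siegel--Weil sections attached to the two Hermitian spaces $V'$ of dimension $n$. In our notation this gives
\begin{equation}\label{E:KS}
I(V)=\{\Phi_f: f\in C_c^\infty(\fq(V))\}.
\end{equation}
In particular $r_!f\in L^2(\Herm(V))$.

\subsection{Reduction to the semistable locus}
Call a Lagrangian \emph{semistable} if the binary form $\det(sA+tB)$ of a frame is not identically zero. Let $I^{ss}(V)\subset I(V)$ consist of the sections supported in this open set. The set is covered by the $\SL_2(F)$-translates of $\Herm(V)$, so a partition of unity gives
\begin{equation}\label{E:cover}
I^{ss}(V)=\sum_{g\in\SL_2(F)}C_c^\infty(\Herm(V))|g.
\end{equation}
Let $I^0(V)$ be the span of the differences $h\Phi-\Phi$ with $h\in U(V)$ and $\Phi\in I(V)$.

\begin{Prop}\label{P:unstable}
We have $I(V)=I^{ss}(V)+I^0(V)$.
\end{Prop}
\begin{proof}
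We must show that the sections over the closed set of unstable Lagrangians carry no non-zero $U(V)$-invariant functional. The action is algebraic, so by \cite[6.9 and 6.15]{BZ} it suffices to treat one orbit at a time. Let $\ell$ be unstable, with stabilizer $G_\ell$. The group $G_\ell$ acts on the fiber at $\ell$ by a character of absolute value $|\det(h|\ell)|_E^{\pm n/2}$. By Frobenius reciprocity, it is enough to find $h\in G_\ell$ with
\begin{equation}\label{E:modulus}
|\det(h|\ell)|_E^{n/2}\neq|\det(\Ad h\,|\Lie G_\ell)|^{\pm1}.
\end{equation}

The two projections $\ell\rightrightarrows V$ form a representation $N$ of the Kronecker quiver over $E$. We recall Kronecker's theory \cite[Section 3.2]{Ri}. A representation with dimension vector $(l,d)$ has \emph{defect} $l-d$. An indecomposable one has defect $1$, $0$ or $-1$, and if the defect is $0$ its binary form is non-zero. If $N_1,N_2$ are indecomposable and $N_1$ has the smaller defect, then $\Hom(N_2,N_1)=0$ and $\Ext^1(N_1,N_2)=0$. The Euler form then gives
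\begin{equation}\label{E:Euler}
\dim\Hom(N_1,N_2)=l_1l_2+d_1d_2-2l_1d_2.
\end{equation}
Our $N$ has defect $0$ and vanishing binary form. So it has the same number $k\geq1$ of summands of defect $1$ and of defect $-1$.

The algebra $\End(N)$ consists of the elements of $\End(V)$ preserving $\ell$. It is stable under $*$ because $\ell$ is Lagrangian, and it equals $\Lie G_\ell\otimes_FE$. If $\ve\in\End(N)$ is idempotent, then $\ve^*\ell$ is the annihilator of $\ve\ell$ in $\ve^*\mathbb W$. Hence $\ve N$ and $\ve^*N$ have opposite defects.

Let $\ve$ be a projection onto the sum of the summands of defect $1$. Writing it as a sum of primitive idempotents, we see that $\ve^*N$ is a sum of $k$ indecomposables of defect $-1$. Therefore $\ve^*\ve=0$. After replacing $\ve$ by the idempotent $\ve-\frac12\ve\ve^*$, which has the same image, we also have $\ve\ve^*=0$. We obtain
\[
N=\ve N\oplus(1-\ve-\ve^*)N\oplus\ve^*N.
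\]
The three terms collect the summands of defects $1,0,-1$. Their dimension vectors are
\[
(m+k,m),\qquad(n-2m,n-2m),\qquad(m-k,m)
\]
for some $m$ with $k\le m\le n/2$.

For $t\in F^\times$, the element $h=t\ve+(1-\ve-\ve^*)+t^{-1}\ve^*$ lies in $G_\ell$. We have $\det(h|\ell)=t^{2k}$, so the left side of \eqref{E:modulus} is $|t|^{2kn}$. On $\End(N)$ there are no negative weights. By \eqref{E:Euler}, the weight $1$ has multiplicity $2k(n-2m)$ and the weight $2$ has multiplicity $2km-k^2$. The right side of \eqref{E:modulus} is thus $|t|^{\pm2k(n-k)}$. Any $t$ with $|t|\ne1$ will do.
\end{proof}

\subsection{An estimate for orbital integrals}
Let $\omega$ be a compact set of separable monic polynomials of degree $n$ with non-zero constant term, and put $\Omega=\chi^{-1}(\omega)\subset\Herm(V)$. By the Weyl integration formula, a function that is integrable on every such $\Omega$ has absolutely convergent orbital integrals almost everywhere. The same formula shows the following.
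\begin{equation}\label{E:closed}
\text{\emph{Matching is preserved under limits that converge in every $L^1(\Omega)$.}}
\end{equation}
On the endoscopic side we use products $\Omega_a\times\Omega_b$ here.

The group $\GL(V)$ acts on $\Herm(V)$ by $g\cdot y=gyg^*$. Let $K'\subset\GL(V)$ be a compact open subgroup and $L\subset\Herm(V)$ a lattice. We say that a function has \emph{level} $(K',L)$ if it is invariant under $K'$ and under translation by $L$. Every element of $I(V)$ has some level.

\begin{Prop}\label{P:estimate}
Given $K'$, $L$ and $\Omega$, there is a constant $C$ such that
\[
\int_\Omega|\Psi(y)|\,dy\le C\|\Psi\|_2
\]
for every $\Psi\in L^2(\Herm(V))$ of level $(K',L)$. The same holds on $\Herm(V_a)\times\Herm(V_b)$.
\end{Prop}
\begin{proof}
The second assertion follows by applying the first in each variable. For the first, let $\|\cdot\|$ be the maximum norm on $\End(V)$ in some basis. Shrinking $K'$ and $L$, we may assume that $K'$ preserves the norm and that $L$ lies in the unit ball. We may also assume that $|\det|$ takes a single value $c_0$ on $\Omega$. For $j\geq1$ put
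\[
S_j=\{y:\ q^{j-1}<\|y\|\le q^j,\ |\det y|=c_0\}.
\]
The unit ball contributes $O(\|\Psi\|_2)$, so it remains to sum over the sets $S_j\cap\Omega$.

We first claim that for some $\delta>0$,
\begin{equation}\label{E:gain}
\|\Psi\bfun_{S_j}\|_2\ll q^{-\delta j}\|\Psi\|_2 .
\end{equation}
The polynomial $l\mapsto\det(y+l)$ has degree $n$. In matrix coordinates the entries of $y$ occur among its coefficients, up to sign. In coordinates on $L$ it therefore has a coefficient of size $\gg\|y\|$. By the elementary sublevel estimate for polynomials of bounded degree, the proportion of $l\in L$ with $|\det(y+l)|\le c_0$ is $\ll\|y\|^{-2\delta}$. Since $\Psi$ is $L$-invariant, \eqref{E:gain} follows.

Next we use the norm descent property for $U(V)\to U(V)/T$, where $T$ runs over the finitely many classes of maximal tori \cite[Section 18]{Ko}. It provides a compact set $B\subset\{|\det|=c_0\}$ and a constant $c$ such that every $y\in S_j\cap\Omega$ lies in $h\cdot B$ for some $h\in U(V)$ with $\|h\|\le q^{cj}$. We enlarge $B$ so that it is open and $K'$-stable. Then $h$ may be moved within its coset modulo $K'\cap U(V)$, and so
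\[
\int_{S_j\cap\Omega}|\Psi|\ll\int_{h\in U(V),\ \|h\|\le q^{cj}}\big\langle|\Psi|\bfun_{S_j},\,h\bfun_B\big\rangle\,dh.
\]
The inner product is that of $L^2(X(V))$ for the invariant measure $|\det y|^{-n}dy$.

By the Plancherel formula of Beuzart-Plessis \cite{BP22}, the representation of $\GL(V)$ on $L^2(X(V))$ is a direct integral of base changes of tempered representations. In particular it is tempered. Both vectors above are $K'$-fixed. So by \cite{CHH} their inner product is $\ll\|\Psi\bfun_{S_j}\|_2\,\Xi(h)$, where $\Xi$ is the Harish-Chandra function of $\GL(V)$.

Let $\delta_0$ be the modulus character of a minimal parabolic subgroup of $U(V)$. We have $\mathfrak{gl}(V)=\mathfrak u(V)\otimes_FE$, so the corresponding modulus for $\GL(V)$ is $\delta_0^2$. For $h$ in the positive chamber of $U(V)$, Harish-Chandra's bound \cite[Section II.1]{Wal03} thus reads
\[
\Xi(h)\ll\delta_0(h)(1+\log\|h\|)^d .
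\]
The Cartan double coset of $h$ in $U(V)$ has volume $\ll\delta_0(h)^{-1}$. Hence the integral of $\Xi$ over $\|h\|\le q^{cj}$ is $\ll j^{d'}$ for some $d'$. Together with \eqref{E:gain}, this gives
\[
\sum_j\int_{S_j\cap\Omega}|\Psi|\ll\sum_jj^{d'}q^{-\delta j}\|\Psi\|_2\ll\|\Psi\|_2.\qedhere
\]
\end{proof}

\subsection{Proof of Theorem \ref{T:transfer}(1) and (2)}
We first extend the Fourier compatibility of Theorem \ref{T:classical} to the functions at hand.

\begin{Lem}\label{L:extend}
\begin{enumerate}
\item Let $\Phi\in I^{ss}(V)$ and $\Phi'\in I^{ss}(V_a)\otimes I^{ss}(V_b)$. If $\Phi\lra\gamma\Phi'$, then $\check\Phi\lra\check\Phi'$.
\item Let $f\in C_c^\infty(\fq(V))$ and $f'\in C_c^\infty(\fq(V_a)\times\fq(V_b))$. If $f\lra f'$, then $\Phi_f\lra\gamma\Phi_{f'}$.
\end{enumerate}
\end{Lem}
\begin{proof}
(1) Let $\|P\|$ be the largest absolute value of a coefficient of $P$; it is multiplicative in $P$. Let $\Phi_N$ be the restriction of $\Phi$ to $\|\chi(y)\|\le q^N$. Let $\Phi'_N$ be the restriction of $\Phi'$ to $\|\chi(y_a)\chi(y_b)\|\le q^N$. Then $\Phi_N\lra\gamma\Phi'_N$.

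Choose frames for the points of the support of $\Phi$ within a compact set. If $(A,B)$ is a frame of the graph of $y$, then
\[
\|\chi(y)\|=\|\det(tA-B)\|\,/\,|\det A|.
\]
The numerator is non-zero and locally constant on our compact set, by semistability. So $|\det A|$ is bounded below on the support of $\Phi_N$, and $\Phi_N\in C_c^\infty(\Herm(V))$. Translation by $l$ replaces $(A,B)$ by $(A,B+lA)$. For small $l$ this changes neither the numerator nor the denominator. Hence all the $\Phi_N$ are invariant under one lattice. The same applies to $\Phi_N'$.

By Theorem \ref{T:classical}, $\check\Phi_N\lra\check\Phi'_N$. These functions are supported in fixed lattices and converge in $L^2$ to $\check\Phi$ and $\check\Phi'$. They therefore converge in $L^1$, and \eqref{E:closed} applies.

(2) Let $\varphi_N$ be the restriction of $r_!f$ to $v(\det y)\le N$. Let $\varphi_N'$ be the restriction of $r_!f'$ to $v(\det y_a\det y_b)\le N$. These are matching test functions, so $\hat\varphi_N\lra\gamma\hat\varphi_N'$. The $\varphi_N$ are supported in one lattice and are invariant under one compact open subgroup of $\GL(V)$. So the $\hat\varphi_N$ have a common level, and they converge to $\Phi_f$ in $L^2$. The same holds for $\hat\varphi'_N$. Now apply Proposition \ref{P:estimate} and \eqref{E:closed}.
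\end{proof}

\begin{proof}[Proof of Theorem \ref{T:transfer}(1)]
Let $f\in C_c^\infty(\fq(V))$. By Proposition \ref{P:unstable} and \eqref{E:cover}, we may write $\Phi_f=\Phi_0+\Phi_1$, where $\Phi_0\in I^0(V)$ and $\Phi_1=\sum_i\varphi_i|g_i$ with $\varphi_i\in C_c^\infty(\Herm(V))$ and $g_i\in\SL_2(F)$. By Theorem \ref{T:classical}, choose $\varphi_i'$ with $\varphi_i\lra\gamma\varphi_i'$. Put
\[
\Phi'=\sum_i\varphi_i'|g_i\in I^{ss}(V_a)\otimes I^{ss}(V_b).
\]
Then $\Phi_1\lra\gamma\Phi'$ by Lemma \ref{L:Mobius}, and so $\check\Phi_1\lra\check\Phi'$ by Lemma \ref{L:extend}(1).

By \eqref{E:KS} for $V_a$ and $V_b$, we have $\check\Phi'=r_!f'$ for some $f'\in C_c^\infty(\fq(V_a)\times\fq(V_b))$. By \eqref{E:KS} for $V$, the difference $r_!f-\check\Phi_1=\check\Phi_0$ is a sum of terms $h\,r_!f_1-r_!f_1$. Its orbital integrals therefore vanish, and $f\lra f'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:transfer}(2)]
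The operator $\calf$ preserves each component, so it suffices to treat functions $f\lra f'$ on $\fq(V)$ and $\fq(V_a)\times\fq(V_b)$. By Lemma \ref{L:extend}(2), $\Phi_f\lra\gamma\Phi_{f'}$. Write $\Phi_f=\Phi_0+\Phi_1$ and $\Phi_{f'}=\Phi_0'+\Phi_1'$, where $\Phi_1,\Phi_1'$ have semistable support and $\Phi_0,\Phi_0'$ vanish in the coinvariants. By Proposition \ref{P:estimate}, the orbital integrals of all sections converge almost everywhere, so those of $\Phi_0$ and $\Phi_0'$ vanish.

Thus $\Phi_1\lra\gamma\Phi_1'$, and $\Phi_1|\sigma\lra\gamma\Phi_1'|\sigma$ by Lemma \ref{L:Mobius}. By Lemma \ref{L:extend}(1), the inverse Fourier transforms of $\Phi_1|\sigma$ and $\Phi'_1|\sigma$ match. The sections $\Phi_0|\sigma$ and $\Phi_0'|\sigma$ again vanish in the coinvariants. So by \eqref{E:sigma}, these inverse transforms have the same orbital integrals as $\calf f$ and $\calf f'$.
\end{proof}

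\section{Descent and transfer on the variety}
We now prove Theorem \ref{T:transfer}(3). Every monic polynomial factors uniquely as $P=P^{(1)}P^{(2)}$, where the roots of $P^{(1)}$ have absolute value $<1$ and those of $P^{(2)}$ have absolute value $\geq1$. By Hensel's lemma, the degrees of the factors are locally constant and the factors vary continuously. Let $Q^{(i)}(V)\subset Q(V)$ be the open and closed subset on which $\chi(r(x))=\chi(r(x))^{(i)}$.

\begin{Lem}\label{L:pure}
Every $f\in C_c^\infty(Q^{(i)}(V))$ matches a function in $C_c^\infty(Q^{(i)}(V_a)\times Q^{(i)}(V_b))$.
\end{Lem}
\begin{proof}
On $Q^{(2)}(V)$ the operator $r(x)$ is invertible, so $f^\flat\in C_c^\infty(\fq(V))$. Its invariants lie in a compact open set $\omega$ of polynomials not vanishing at $-1$. Take a transfer of $f^\flat$ and multiply it by $\bfun_\omega(P_aP_b)$. The result is $\eta(-1)^{ab}f'^\flat$ for a test function $f'$, and $f\lra f'$ by Lemma \ref{L:Mobius}(2). The map $x\mapsto1-x$ sends $Q^{(1)}(V)$ into $Q^{(2)}(V)$, so Lemma \ref{L:Mobius}(3) gives a transfer for $i=1$ as well. In both cases we may then restrict $f'$ to the locus $P_aP_b=(P_aP_b)^{(i)}$.
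\end{proof}

\begin{proof}[Proof of Theorem \ref{T:transfer}(3)]
For $x\in Q(V,V')$, the self-adjoint operator $c=1-(x-\pi)^2$ commutes with $x$ and $\pi$, and $c|_V=r(x)$. It has the same characteristic polynomial $P$ on $V$, on $V'$ and on the image of $x$. Indeed this is clear for $x=x_Z$, and such points are dense. The kernels of $P^{(1)}(c)$ and $P^{(2)}(c)$ therefore give orthogonal decompositions
\[
V=V^{(1)}\oplus V^{(2)},\qquad V'=V'^{(1)}\oplus V'^{(2)},\qquad x=x^{(1)}\oplus x^{(2)},
\]
with $x^{(i)}\in Q^{(i)}(V^{(i)})$. These depend continuously on $x$. By Witt's theorem, such decompositions of $(V,V')$ form finitely many $H$-orbits, and each orbit is open. So $Q(V,V')$ is a finite disjoint union of the induced spaces
\[
H\times_{H^{(1)}\times H^{(2)}}\big(Q^{(1)}(V^{(1)},V'^{(1)})\times Q^{(2)}(V^{(2)},V'^{(2)})\big).
\]
It follows that a test function on $Q(V)$ has the same orbital integrals as a family of test functions on the spaces $Q^{(1)}(V^{(1)})\times Q^{(2)}(V^{(2)})$. The family is indexed by the classes of decompositions of $V$, and every family arises in this way.

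By linearity, we may assume that $f$ corresponds to $f_1\otimes f_2$ on one of these spaces and to zero on the others. Put $n_i=\dim V^{(i)}$. The pairs $(P_a,P_b)$ split into finitely many open and closed sets, according to $a_i=\deg P_a^{(i)}$ and $b_i=\deg P_b^{(i)}$. It suffices to realize the restriction of $\Orb^{a,b}(f)$ to each such set as a stable orbital integral. This restriction vanishes unless $a_i+b_i=n_i$. In that case \eqref{E:kappa} gives
\[
\Orb^{a,b}(f;P_a,P_b)=\nu\big(D(P_a^{(1)},P_b^{(2)})\,D(P_a^{(2)},P_b^{(1)})\big)\prod_{i=1,2}\Orb^{a_i,b_i}\big(f_i;P_a^{(i)},P_b^{(i)}\big).
\]
The two resultants never vanish, so the first factor is locally constant.

Choose orthogonal decompositions $V_a=V_{a_1}\oplus V_{a_2}$ and $V_b=V_{b_1}\oplus V_{b_2}$ in which all summands have quasi-split unitary groups. This is possible: if one of the two dimensions is even, take that summand hyperbolic. By Lemma \ref{L:pure}, the right side above is then the stable orbital integral of a test function on
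\[
Q^{(1)}(V_{a_1})\times Q^{(2)}(V_{a_2})\times Q^{(1)}(V_{b_1})\times Q^{(2)}(V_{b_2}).
\]
By the first paragraph, applied to $V_a$ and $V_b$, this function lifts to a test function on $Q(V_a)\times Q(V_b)$ that corresponds to zero for all other decompositions. The lift has the required stable orbital integrals.
\end{proof}

\part{The fundamental lemma}\label{Part2}
From now on $E/F$ is unramified and $\psi$ has conductor $\calo_F$. We extend $v$ to $E$ and put
\[
\tau=\nu(\vp)=-q^{-1}.
\]
Let $V_n=E^n$ with the identity form. Put $\Lam_n=\calo_E^n$, $K_E=\GL_n(\calo_E)$, $\Herm_n=\Herm(V_n)$ and $X_n=X(V_n)$. Hyperspecial subgroups and lattices of integral matrices have volume $1$. Functions on $\fq(V_n,V_n)=\End(V_n)$ or on $Q_n$ are extended by zero to the other component. We have $\gamma(V_n,V_n)=1$ and $\eta(-1)=1$.

Our starting point is \cite[Theorem 3.5, Lemmas 3.2 and 3.11]{LeFL}. We write the Satake transform of $\GL_n(E)$ in the variables $\zeta_i=q^{n-1}Z_i$, where the $Z_i$ are the usual ones. Thus $\bfun_{\End(\Lam_n)}$ has transform $\prod_i(1-\zeta_i)^{-1}$.

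\begin{Thm}[Leslie]\label{T:Leslie}
Let $h$ and $h'$ lie in the spherical Hecke algebras of $\GL_n(E)$ and $\GL_a(E)\times\GL_b(E)$, and suppose that they have the same Satake transform in the variables $\zeta$. Then $h\lra h'$ as functions on the Lie algebras $\fq$.
\end{Thm}

\section{A fundamental lemma for Hermitian matrices}

\subsection{The transform of Hironaka}
For $\lam_1\geq\dots\geq\lam_n$ in $\zz$, let $\bfun^X_\lam$ be the indicator function of the orbit $K_E\cdot\vp^\lam\subset X_n$. These functions form a basis of $\calh(X_n)=C_c^\infty(X_n)^{K_E}$. Define an isomorphism $S:\calh(X_n)\to\cc[z_1^{\pm1},\dots,z_n^{\pm1}]^{S_n}$ by
\[
S(\bfun_\lam^X)=\tau^{\sum_i(i-1)\lam_i}P_\lam(z;\tau),
\]
where $P_\lam$ is the Hall--Littlewood polynomial. Let $d_j$ be the $j$-th leading principal minor, and put
\[
\e_z(y)=(qz_n)^{v(d_n(y))}\prod_{j<n}(-qz_j/z_{j+1})^{v(d_j(y))}.
\]
Hironaka's explicit formula \cite[Section 2]{H99} says that for $\varphi\in\calh(X_n)$ and small $|z_j/z_{j+1}|$,
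\begin{equation}\label{E:Hironaka}
\int\varphi(y)\e_z(y)\,dy=c(z)S(\varphi)(z),\qquad c(z)=c_n\prod_{i<j}\frac{z_j-q^{-1}z_i}{z_j+z_i},\quad c_n\neq0 .
\end{equation}
Our $z_i$ is $-q^{z_i+(n-1)/2}$ in her variables.

By a \emph{formal sum} we mean an arbitrary sum $\sum_{d\in\zz}s_d$, with $s_d$ a homogeneous symmetric Laurent polynomial of degree $d$. Suppose that the restrictions $\varphi_d$ of a function $\varphi$ to $v(\det)=d$ all lie in $\calh(X_n)$. We then write $S(\varphi)$ for the formal sum $\sum_dS(\varphi_d)$. Put
\[
z_i^\vee=(qz_i)^{-1},\qquad\delta(z)=\prod_i(1-z_i).
\]
By \cite[III.4, Example 1]{Mac}, we have $S(\bfun_{\Herm_n(\calo_F)})=\delta(z)^{-1}$.

The next result is Hironaka's functional equation \cite{H98}. We include a proof in our normalization, valid for every $p$.

\begin{Prop}\label{P:FE}
For $\varphi\in C_c^\infty(\Herm_n)^{K_E}$ we have the identity of formal sums
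\[
\delta(z)\,S(\hat\varphi)(z)=\delta(z^\vee)\,S(\varphi)(z^\vee).
\]
\end{Prop}
\begin{proof}
The integral of $\e_z$ over $\Herm_n(\calo_F)$ is a power series in the variables $-z_j/z_{j+1}$ and $z_n$, with non-negative coefficients. It is the Taylor series of $c(z)/\delta(z)$, which is holomorphic on the unit polydisc in these variables. By scaling, $\e_z$ is therefore locally integrable when $|z_1|<\dots<|z_n|<1$. Let $\e_z^*$ be defined like $\e_z$, but with the lower right minors and the parameter $(z_n^\vee,\dots,z_1^\vee)$. Both functions are locally integrable in the domain
\[
q^{-1}<|z_1|<\dots<|z_n|<1 .
\]
We claim that in this domain, for all $\varphi\in C_c^\infty(\Herm_n)$,
\begin{equation}\label{E:zeta}
\int\hat\varphi\,\e_z=\frac{\delta(z^\vee)}{\delta(z)}\int\varphi\,\e_z^*.
\end{equation}

We argue by induction on $n$, the case $n=0$ being trivial. Write $z'=(z_2,\dots,z_n)$ and
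\[
y=\begin{pmatrix}t&tu^*\\tu&tuu^*+y'\end{pmatrix},\qquad Y=\begin{pmatrix}s&x^*\\x&Y'\end{pmatrix},\qquad s_1=s-x^*Y'^{-1}x.
\]
Then
\begin{align*}
\e_z(y)\,dy&=(qz_1)^{v(t)}\nu(t)^{n-1}\e_{z'}(y')\,dt\,du\,dy',\\
\e_z^*(Y)&=z_1^{-v(s_1)}\nu(\det Y')^{-1}\e^*_{z'}(Y').
\end{align*}
For fixed $t\neq0$, the function $y'\mapsto\int\hat\varphi(y)\,du$ is a test function. By Weil's formula for the Gaussian integral in $u$, its inverse Fourier transform at an invertible $Y'$ is
\[
\nu(t^{n-1}\det Y')^{-1}\iint\varphi(Y)\psi(ts_1)\,ds\,dx.
\]
Apply the inductive hypothesis to this function and integrate over $v(t)=k$. The left side of \eqref{E:zeta} becomes
\[
\frac{\delta(z'^\vee)}{\delta(z')}\sum_k\int\varphi(Y)\,\nu(\det Y')^{-1}\e_{z'}^*(Y')\Big((qz_1)^k\int_{v(t)=k}\psi(ts_1)\,dt\Big)dY.
\]
The term in parentheses is at most $|z_1|^k$ in absolute value, and vanishes for $k<-v(s_1)-1$. Since $\e_z^*$ is locally integrable, we may sum over $k$ first. The sum equals $z_1^{-v(s_1)}(1-z_1^\vee)/(1-z_1)$. This proves \eqref{E:zeta}.

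Now let $\varphi$ be $K_E$-invariant. The function $c(z)$ does not vanish in our domain and is invariant under $z\mapsto(z_n^\vee,\dots,z_1^\vee)$. So \eqref{E:Hironaka} and \eqref{E:zeta} give the stated identity between absolutely convergent series. Replacing $z$ by $\theta z$ with $|\theta|=1$ and comparing Fourier coefficients in $\theta$ gives the formal identity.
\end{proof}

\subsection{The fundamental lemma for $X_n$}
\begin{Thm}\label{T:Herm}
If $\varphi\in\calh(X_n)$ and $\varphi'\in\calh(X_a)\otimes\calh(X_b)$ satisfy
\[
S(\varphi)(z_1,\dots,z_n)=(S\otimes S)(\varphi')(z_1,\dots,z_a;z_{a+1},\dots,z_n),
\]
then $\varphi\lra\varphi'$.
\end{Thm}
\begin{proof}
Let $\calm$ be the space of transforms $S(\varphi)$ for which the theorem holds. It is graded, and it contains $1$ by Theorem \ref{T:Leslie} for $h=\bfun_{K_E}$. Replacing $\varphi(y)$ by $\varphi(\vp^{-1}y)$ multiplies $S(\varphi)$ by $\tau^{\binom n2}z_1\cdots z_n$. Since $\binom n2=\binom a2+\binom b2+ab$, Lemma \ref{L:Mobius}(1) shows that $\calm$ is stable under multiplication by $(z_1\cdots z_n)^{\pm1}$. Write
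\[
\frac{\delta(z^\vee)}{\delta(z)}=\prod_i(-qz_i)^{-1}\sum_{j\geq0}g_j(z),\qquad\sum_{j\ge0}g_j=\exp\sum_{k\geq1}\frac{1-q^k}{k}\sum_iz_i^k,
\]
with $g_j$ homogeneous of degree $j$. This factor is a product over the variables, so it is the same on the two sides.

Let $S(\varphi)\in\calm$ be homogeneous. Then $\hat\varphi\lra\gamma\hat\varphi'$ by Theorem \ref{T:classical}. For $S(\varphi)=1$, Proposition \ref{P:FE} shows that the lowest component of $S(\hat\varphi)$ is $\prod_i(-qz_i)^{-1}$. This already lies in $\calm$, which forces $\gamma=1$. In general, Proposition \ref{P:FE} now gives $g_j(z)S(\varphi)(z^\vee)\in\calm$ for all $j$. The case $j=0$ shows that $\calm$ is stable under $z\mapsto z^\vee$. Hence it is stable under multiplication by every $g_j$. The $g_j$ generate the same algebra as the power sums, so $\calm$ is the whole ring.
\end{proof}

\section{The spherical transform for $Q_n$}\label{S:spherical}

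\subsection{Orbits and charts}
Let $\Lam=\Lam_n\oplus\Lam_n$. A basis of $\Lam$ gives a chart $Z\mapsto\sspan\binom1Z$ on the Grassmannian of $n$-planes in $E^{2n}$. We use two bases. In the \emph{standard} basis the Gram matrix of $\binom1Z$ is $1+Z^*Z$. In a \emph{hyperbolic} basis it is $Z+Z^*$.

For a partition $\lam$ with at most $n$ parts, let $\bfun_\lam$ be the indicator function of the set of $\ell\in Q_n$ such that $\ell\cap\Lam$ has Gram matrix $\vp^\lam$. This set is a single $K$-orbit. Indeed, Witt's theorem over the residue field lets us move $\ell$ by $K$ to the graph of an integral $Z$ in the hyperbolic chart. The Siegel parabolic subgroup of $K$ is then transitive on the integral $Z$ with $Z+Z^*\in K_E\cdot\vp^\lam$. So the $\bfun_\lam$ form a basis of $\calh(Q_n)$, and $\bfun_0=\bfun_{Q_n(\calo_F)}$.

For a $2n\times n$ matrix $A$ of rank $n$, let $-m(A)$ be the least valuation of a maximal minor. Let $G(A)$ be its Gram determinant. Write $m(Z)=m\binom1Z$; this is the length of $\Lam_n/(\Lam_n\cap Z^{-1}\Lam_n)$. If $\sspan A$ lies in the orbit indexed by $\lam$, then
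\begin{equation}\label{E:size}
|\lam|=v(G(A))+2m(A).
\end{equation}

\subsection{The intertwining operator}
Let $T$ be an indeterminate. Let $\calj(T)$ be the space of functions
\[
\Theta(A)=\Theta_0(\sspan A)\,(\tau^nT)^{2m(A)},
\]
where $\Theta_0$ is a locally constant $\cc(T)$-valued function on the Grassmannian. This is the space of rational sections of the degenerate principal series of $\GL_{2n}(E)$, with unitary axis $|T|=1$. In either chart, expansion in $T$ turns $\Theta$ into a Laurent series with coefficients in $C_c^\infty(\End(V_n))$. We let $\calf$ act on it coefficient by coefficient. We define $\calj(T^{-1})$ in the same way, and expand its elements in $T^{-1}$.

We use the following standard facts (see \cite{Ka} and \cite[Section 5]{LR}). For invertible $Y$, the series $\calf\Theta(Y)$ is the expansion of a rational function. It is a Laurent polynomial if the values of $\Theta_0$ are Laurent polynomials. There is a $\GL_{2n}(\calo_E)$-equivariant $\cc(T)$-linear map $M:\calj(T)\to\calj(T^{-1})$ such that
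\begin{equation}\label{E:M}
\calf(M\Theta)(Y)=T^{-2v(\det Y)}\,\calf\Theta(Y)\qquad(Y\in\GL_n(E)).
\end{equation}
Indeed, $\calf\Theta(Y)$ is the generalized Whittaker functional, and $M$ is the standard intertwining operator normalized so that \eqref{E:M} holds at $Y=1$. The action of the Levi subgroup then gives the general case. By equivariance, \eqref{E:M} holds in both charts.

For $f\in\calh(Q_n)$ define
\[
f_{[T]}(A)=f(\sspan A)\,(\tau^nT)^{-v(G(A))}.
\]
By \eqref{E:size}, this is a $K$-invariant element of $\calj(T)$, and the values of its $\Theta_0$ are Laurent polynomials. We extend the notation linearly to Laurent series $f$ in $T$, and likewise with $T^{-1}$ in place of $T$. The function $(Mf_{[T]})_0$ is $K$-invariant and takes finitely many values. So \eqref{E:size} shows that
\begin{equation}\label{E:g}
Mf_{[T]}=g_{[T^{-1}]}\quad\text{for a unique}\quad g=\sum_jg_jT^{-j}\in\calh(Q_n)((T^{-1})).
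\end{equation}
Here we compare the two sides on the dense set $G(A)\neq0$. We write $g=Mf$.

\subsection{The constant term}
In the hyperbolic chart, let $\Theta^N(y)$ be the integral of $\Theta$ over the fiber $Z+Z^*=y$, taken coefficient by coefficient. If $\Theta$ is $K$-invariant, the coefficients of $\Theta^N$ lie in $C_c^\infty(\Herm_n)^{K_E}$. For Hermitian $Y$ we have $\Tr_{E/F}\tr ZY=\tr((Z+Z^*)Y)$, so
\begin{equation}\label{E:restrict}
\widehat{\Theta^N}=\calf\Theta|_{\Herm_n}.
\end{equation}
For $f\in\calh(Q_n)$, define a formal sum $\Sigma_f$ by
\[
S\big((f_{[T]})^N\big)(z)=\Sigma_f(z/T).
\]
By \eqref{E:size}, on the orbit indexed by $\lam$ we have $v(\det y)\le|\lam|$, with equality exactly when $Z$ is integral. Hence
\begin{equation}\label{E:top}
\Sigma_{\bfun_\lam}=\tau^{-n|\lam|}S(\bfun^X_\lam)+\text{terms of degree less than }|\lam|.
\end{equation}
So $f\mapsto\Sigma_f$ is injective, with values in the ring of formal sums whose degree is bounded above. In that ring $\Sigma_{\bfun_0}$ is a unit. We define
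\[
\Sph(f)=\Sigma_f/\Sigma_{\bfun_0}.
\]

Let $\calr_n$ be the ring of symmetric polynomials in $z_1+z_1^\vee,\dots,z_n+z_n^\vee$. In the variables $u_i=q^{1/2}z_i$ it is the representation ring of $\Sp_{2n}(\cc)$. Put $\calp(T)=\delta(Tz)\delta(Tz^\vee)$ and
\begin{equation}\label{E:Gamma}
\Gamma_n=\frac{\calp(T)}{\calp(T^{-1})}=(q^{-1}T^2)^n\exp\sum_{k\geq1}\frac{1-q^k}{k}\,T^{-k}\sum_i\big(z_i^k+(z_i^\vee)^k\big).
\end{equation}
The second expression shows that the coefficients of $\Gamma_n\in\calr_n((T^{-1}))$ generate the algebra $\calr_n$.

\begin{Prop}\label{P:spherical}
\begin{enumerate}
\item For $f\in\calh(Q_n)$ we have $\Sph(Mf)=\Gamma_n\Sph(f)$.
\item The map $\Sph$ is a linear isomorphism $\calh(Q_n)\to\calr_n$.
\item For $h$ in the spherical Hecke algebra of $U(2n)$, we have
\[
\Sph(h*f)=\Sat(h)(u_1^2,\dots,u_n^2)\Sph(f).
\]
\end{enumerate}
\end{Prop}
\begin{proof}
(1) Let $g=Mf$, $A=(f_{[T]})^N$ and $B=(g_{[T^{-1}]})^N$. We work with arbitrary sums over all degrees in $z$ and all powers of $T$. Such sums may be multiplied by Laurent polynomials, and $z$ may be replaced in them by $T^kz$ or by $z^\vee$. With $\Sigma_g=\sum_j\Sigma_{g_j}T^{-j}$, we have
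\[
S(A)(z)=\Sigma_f(z/T),\qquad S(B)(z)=\Sigma_g(Tz).
\]
By \eqref{E:M} and \eqref{E:restrict}, $S(\hat B)(z)=S(\hat A)(T^{-2}z)$. Multiply this by $\delta(z)\delta(T^{-2}z)$ and apply Proposition \ref{P:FE} to each coefficient. We get
\[
\delta(T^{-2}z)\,\delta(z^\vee)\,\Sigma_g(Tz^\vee)=\delta(z)\,\delta(T^2z^\vee)\,\Sigma_f(Tz^\vee).
\]
The substitution $z\mapsto Tz^\vee$ turns this into $\calp(T^{-1})\Sigma_g=\calp(T)\Sigma_f$. Both sides are now Laurent series in $T^{-1}$, and we may divide by $\calp(T^{-1})\Sigma_{\bfun_0}$.

(2) The image of $\Sph$ contains $1$. By (1) it is stable under multiplication by the coefficients of $\Gamma_n$, so it contains $\calr_n$. Consider the polynomials of degree at most $d$ in $\calr_n$. By \eqref{E:top}, their preimage lies in the span of the $\bfun_\lam$ with $|\lam|\le d$. These two spaces have the same dimension, so $\Sph$ identifies them.

(3) In the hyperbolic chart, with $y=Z+Z^*$, the invariant measure on $Q_n$ is $|\det y|^{-2n}dZ$. Take the ratios $|z_j/z_{j+1}|$ small, and then $|z_n|$ large. By \eqref{E:Hironaka}, $c(z)\Sigma_f(z)$ is the absolutely convergent integral of $f$ against $\nu(\det y)^n\e_z(y)$ for this measure.

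Consider the Borel subgroup of $U(2n)$ acting by $Z\mapsto tZt^*+Z_0$, with $t$ lower triangular and $Z_0$ skew-Hermitian. The function $\nu(\det y)^n\e_z(y)$ transforms under it by the character
\[
\prod_i(q^{1-2i}u_i^2)^{v(t_{ii})}.
\]
The square root of the modulus character is $\prod_iq^{(1-2i)v(t_{ii})}$. So (3) follows from the Iwasawa decomposition.
\end{proof}

This completes the definition of the map $\xi$ in Theorem \ref{T:FL}. It corresponds under $\Sph$ to the inclusion $\calr_n\subset\calr_a\otimes\calr_b$.

\section{The proof of Theorem \ref{T:FL}}
We now work in the standard chart, where
\[
f_{[T]}(Z)=f^\flat(Z)\,T^{-v(\det(1+Z^*Z))}.
\]
We say that two Laurent series match if their coefficients do. The exponent $v(\det(1+Z^*Z))$ depends only on $\chi(Z^*Z)$, and is additive under products of polynomials. On the locus where it equals $d$, the coefficient of $T^j$ in $f_{[T]}$ is $\flat$ applied to the coefficient of $T^{j+d}$ in $f$. So Lemma \ref{L:Mobius}(2) gives, for Laurent series $f$ and $f'$,
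\begin{equation}\label{E:chart}
f\lra f'\quad\Longleftrightarrow\quad f_{[T]}\lra f'_{[T]}.
\end{equation}
The same holds with $T^{-1}$ in place of $T$.

\subsection{The unit element}
\begin{Prop}\label{P:unit}
The function $\bfun_0\in\calh(Q_n)$ matches $\bfun_0\otimes\bfun_0\in\calh(Q_a)\otimes\calh(Q_b)$.
\end{Prop}
\begin{proof}
Consider the series
\[
B_n=\prod_{j=1}^n(1-q^{-2j}T^2)^{-1}\sum_\lam(\tau^nT)^{|\lam|}\bfun_\lam\in\calh(Q_n)[[T]].
\]
Put $U=q^{-2n}T^2$. By \eqref{E:size} and the formula for the zeta function of a lattice,
\[
(B_n)_{[T]}(Z)=U^{m(Z)}\prod_{i=0}^{n-1}(1-q^{2i}U)^{-1}=\sum_{\Lam'\subset\Lam_n\cap Z^{-1}\Lam_n}U^{\operatorname{length}(\Lam_n/\Lam')},
\]
where $\Lam'$ runs over lattices. On $\GL_n(E)$, the right side is the convolution of $\bfun_{\End(\Lam_n)}$ with the function $g\mapsto\bfun_{\End(\Lam_n)}(g^{-1})U^{-v(\det g)}$. Its Satake transform is therefore
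\[
\prod_{i=1}^n(1-\zeta_i)^{-1}(1-q^{-2}T^2\zeta_i^{-1})^{-1}.
\]
The factors of this product do not depend on $n$. Apply Theorem \ref{T:Leslie} to each coefficient of $T$, on each set $v(\det Z)=d$. We find that $(B_n)_{[T]}\lra(B_a\otimes B_b)_{[T]}$. Hence $B_n\lra B_a\otimes B_b$ by \eqref{E:chart}. The proposition is the constant term of this relation.
\end{proof}

\subsection{Conclusion}
\begin{Prop}\label{P:M}
Let $f\in\calh(Q_n)$ and $f'\in\calh(Q_a)\otimes\calh(Q_b)$. If $f\lra f'$, then $Mf\lra(M\otimes M)f'$.
\end{Prop}
\begin{proof}
Put $\Theta=f_{[T]}$ and $\Theta'=f'_{[T]}$. Then $\Theta\lra\Theta'$ by \eqref{E:chart}, and so $\calf\Theta\lra\calf\Theta'$ by Theorem \ref{T:transfer}(2). At invertible $Y$ these series are Laurent polynomials. The exponent $2v(\det Y)=v(\det Y^*Y)$ in \eqref{E:M} depends only on $\chi(Y^*Y)$, and is additive under products of polynomials. Hence
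\[
\calf(M\Theta)\lra\calf((M\otimes M)\Theta').
\]
The coefficients of these series are test functions on the Lie algebras, and $\calf^4=1$ on the split components. Three more applications of Theorem \ref{T:transfer}(2) give $M\Theta\lra(M\otimes M)\Theta'$. We conclude by \eqref{E:g} and \eqref{E:chart}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:FL}]
Let $\calm\subset\calr_n$ be the space of transforms $\Sph(f)$ for which $f\lra\xi(f)$. Since $\xi(f)$ is extended by zero to the other components, this relation includes the vanishing assertion. By Proposition \ref{P:unit}, $1\in\calm$.

By \eqref{E:Gamma}, the inclusion $\calr_n\subset\calr_a\otimes\calr_b$ sends $\Gamma_n$ to $\Gamma_a\otimes\Gamma_b$. So Proposition \ref{P:spherical}(1) gives $\xi(Mf)=(M\otimes M)\xi(f)$. By Proposition \ref{P:M}, the space $\calm$ is therefore stable under multiplication by every coefficient of $\Gamma_n$. These coefficients generate $\calr_n$, so $\calm=\calr_n$. This is the first assertion. The second follows from it by Proposition \ref{P:spherical}(3).
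\end{proof}

\end{document}
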